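\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theor}{Theorem}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\sph}{\mathbb{S}^{n-1}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Endpoint estimates for Christ-Journ\'e commutators]{Poincar\'e-type inequalities along segments and endpoint estimates for Christ-Journ\'e commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Christ-Journ\'e commutators of every order, their nonlinear versions, and their maximal truncations are of weak type $(1,1)$ in all dimensions $n\ge2$. This answers a question of Seeger. For commutators of order at most $n$ we also find the optimal open range of Lebesgue exponents, which extends below $L^1$, and all weak-type bounds with an input in $L^1$. Both results come from a Poincar\'e-type inequality along segments, relative to an approximation of the identity.
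\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Christ-Journ\'e commutators are singular integrals in which a Calder\'on-Zygmund kernel is multiplied by averages of rough coefficients over line segments. Let $n\ge2$ and set
\[
m_{x,y}a:=\int_0^1a(y+t(x-y))\,dt,\qquad x,y\in\rn .
\]
The commutator of order $k\geq 1$ and its nonlinear version are
\begin{align}
\C(a_1,\dots,a_k,f)(x)&:=\mathrm{p.v.}\int_{\rn}K(x-y)\prod_{i=1}^k m_{x,y}a_i\,f(y)\,dy,\label{def:C}\\
Tf(x)&:=\mathrm{p.v.}\int_{\rn}K(x-y)\,F(m_{x,y}a)\,f(y)\,dy.\label{def:T}
\end{align}
Here $K$ is a \emph{Calder\'on-Zygmund kernel}: for some $0<\delta\le1$,
\begin{gather}
|K(u)|\le |u|^{-n},\qquad |K(u+v)-K(u)|\le \frac{|v|^\delta}{|u|^{n+\delta}}\quad\text{if } |v|\le \frac{|u|}2,\label{K1}\\
\Big|\int_{r<|u|<R}K(u)\,du\Big|\le1,\qquad 0<r<R<\infty.\label{K2}
\end{gather}
We write $T_\rho$ for the integral in \eqref{def:T} restricted to $|x-y|>\rho$, and $T^*f:=\sup_{\rho>0}|T_\rho f|$. The operators $\C_\rho$ and $\C^*$ are defined likewise.

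Christ and Journ\'e \cite{CJ} proved that, for bounded coefficients and smooth $F$, these operators are bounded on $L^p$, $1<p<\infty$, with polynomial growth in $k$. Seeger, Smart and Street \cite{SSS}, motivated in part by Bressan's mixing problem, extended the bounds for $\C$ to products of Lebesgue spaces in the Banach range. The case $p=1$ lies outside Calder\'on-Zygmund theory, because the kernels need not satisfy H\"ormander's condition. For instance, if $a$ is constant along the rays issuing from $y_0$ and oscillates quickly in the angle, then $m_{x,y_0}a=a(x)$, while $m_{x,y}a$ is small for most other $y$.

The \emph{first-order} commutator is known to be of weak type $(1,1)$. This was proved by Grafakos and Honz\'ik \cite{GH} for $n=2$ and by Seeger \cite{S2} for all $n\geq 2$. At the end of \cite{S2}, Seeger asks whether the same holds for nonlinear $F$. The example above shows the new difficulty: the jump of $m_{x,y}a$ at $y=y_0$ disappears after averaging in $x$, but the jump of $(m_{x,y}a)^2$ does not. Ding and Lai \cite{DL} treated rough homogeneous $K$ and $k=1$ under the assumption $a,\widehat a\in L^1$; see also the recent criterion in \cite{LLS}. As far as we know, the weak type $(1,1)$ for general bounded coefficients has remained open for every $k\ge2$.

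In this article we answer Seeger's question by adapting the method of Bernicot, Maldonado, Moen and Naibo \cite{BMMN}. They compare a product $fg$ with $S_tf\,S_tg$, where $S_t$ is an approximation of the identity, and use a representation formula to dominate the difference by positive potential operators. We compare
\[
\prod_i m_{x,y}a_i\qquad\text{with}\qquad\prod_i m_{x,y}S_\tau a_i .
\]
The second product is smooth. The difference is dominated by potentials of directional pieces of the coefficients, and these pieces are almost orthogonal. The directional decomposition is the one introduced by Seeger in \cite{S1,S2}. The new point is to apply it to the coefficients instead of the output of the operator. This produces a bound in absolute value, which survives products, nonlinearities and truncations.

Section \ref{sec:tools} collects notation and known results. Section \ref{sec:poincare} contains the representation formula and the resulting Poincar\'e-type inequality. In Section \ref{sec:weak} we deduce the following.

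\begin{theor}\label{thm:main1}
Let $n\ge2$ and let $K$ be a Calder\'on-Zygmund kernel.
\begin{enumerate}[(a)]
\item There is $C=C(n,\delta)$ such that, for every $k\ge1$,
\[
\|\C^*(a_1,\dots,a_k,f)\|_{L^{1,\infty}}\le C\,k^2\log^3(2+k)\prod_{i=1}^k\|a_i\|_{L^\infty}\,\|f\|_{L^1}.
\]
\item If $a:\rn\to\re^N$ is bounded and $F\in C^\infty(\re^N)$, then $T^*$ is of weak type $(1,1)$.
\end{enumerate}
\end{theor}

\noindent This is a consequence of Theorem \ref{thm:weak}, in which $F$ is only Lipschitz and the weak $(1,1)$ norm is controlled by the $L^2$ norm plus a logarithm of the Lipschitz constant.

In Sections \ref{sec:multi} and \ref{sec:range} we regard $\C$ as a $(k+1)$-linear operator and let any one of its inputs belong to $L^1$. Multilinear bounds are understood to hold uniformly for the smooth truncations of $K$ defined in Section \ref{sec:tools}.

\begin{theor}\label{thm:main2}
Let $n\geq2$, $1\le k\le n$, and let $K\not\equiv0$ be a Calder\'on-Zygmund kernel. Let $1\le p_1,\dots,p_{k+1}\le\infty$ and $\frac1p=\sum_i\frac1{p_i}$.
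\begin{enumerate}[(a)]
\item If $p_j=1$ for some $j$, then $\C$ is bounded from $L^{p_1}\times\dots\times L^{p_{k+1}}$ into $L^{p,\infty}$ if and only if $p_i>n$ for all $i\ne j$.
\item If all $p_i$ are finite and
\begin{equation}\label{range}
\sum_{i\in J}\frac1{p_i}<1+\frac{|J|-1}{n}\qquad\text{for every nonempty } J\subset\{1,\dots,k+1\},
\end{equation}
then $\C$ is bounded from $L^{p_1}\times\dots\times L^{p_{k+1}}$ into $L^p$. If the opposite strict inequality holds for some $J$, then $\C$ is not bounded into $L^{p,\infty}$.
\end{enumerate}
\end{theor}

\noindent For $k=1$ and $p_1,p_2>1$, condition \eqref{range} reads $p>n/(n+1)$. Bounds below $L^1$ were known for Calder\'on commutators, where the coefficients enter only through the differences $A(x)-A(y)=(x-y)\cdot m_{x,y}\nabla A$; see C.~P.~Calder\'on \cite{Ca} and Lai \cite{L}. Endpoint results for multilinear operators with rough homogeneous kernels appear in \cite{H,Cen}. They do not cover $\C$, whose multilinear kernel is carried by collinear configurations. For $k>n$ we obtain the partial range in Theorem \ref{thm:multi}. We do not determine the optimal range in that case, nor the case of equality in \eqref{range} when all $p_i>1$.

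Quoted theorems are labeled with letters. Numbered statements are proved here.

\section{Notation and known estimates}\label{sec:tools}

All functions are complex-valued and Borel unless stated otherwise. Bounded functions are represented so that $|g|\le\|g\|_{L^\infty}$ everywhere. We write $\av{g}{E}:=|E|^{-1}\int_Eg$, and $M$ is the uncentered Hardy-Littlewood maximal operator over balls. A cube $Q$ has center $c_Q$ and diameter $d(Q)$, and $Q^*:=B(c_Q,3d(Q))$.

Fix an even function $\varphi\in C_c^\infty(B(0,1))$ with $\varphi\ge0$ and $\int\varphi=1$. Our approximation of the identity is $S_\tau g:=\tau^{-n}\varphi(\cdot/\tau)*g$.

Fix a smooth radial $\eta\ge0$, supported in $\{1/2\le|u|\le2\}$, with $\sum_{l\in\mathbb Z}\eta(2^{-l}u)=1$ for $u\neq0$. Put $K_r(u):=K(u)\eta(u/r)$. By \eqref{K1},
\begin{equation}\label{Kr}
|K_r(u)|\lesssim r^{-n},\qquad |K_r(u)-K_r(u')|\lesssim r^{-n}\big(|u-u'|/r\big)^\delta .
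\end{equation}
The \emph{smooth truncations} of $K$ are the sums $\sum_{l=l_1}^{l_2}K_{2^l}$. They satisfy \eqref{K1} and \eqref{K2} up to a uniform constant. By Fatou's lemma, uniform bounds for them pass to the principal value whenever it exists.

\begin{thm}[\cite{CJ}, \cite{SSS}]\label{thm:A}
Let $K$ be a Calder\'on-Zygmund kernel with compact support in $\rn\setminus\{0\}$. If $1<p_i\le\infty$ and $0<\frac1p=\sum_{i=1}^{k+1}\frac1{p_i}<1$, then
\[
\|\C(f_1,\dots,f_{k+1})\|_{L^p}\le C\,k^2\log^3(2+k)\prod_{i=1}^{k+1}\|f_i\|_{L^{p_i}} .
\]
The constant $C$ depends only on $n$, $\delta$ and the exponents. It is independent of $k$ when $p_1=\dots=p_k=\infty$ and $p_{k+1}=2$.
\end{thm}

Sharp and smooth truncations differ by at most a multiple of $\prod_i\|a_i\|_{L^\infty}Mf$. Hence
\begin{equation}\label{L2}
\sup_{\rho>0}\|\C_\rho(a_1,\dots,a_k,f)\|_{L^2}\lesssim k^2\log^3(2+k)\prod_{i=1}^k\|a_i\|_{L^\infty}\|f\|_{L^2}.
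\end{equation}

We say that a $(k+1)$-linear operator $\mathcal T$ is of \emph{restricted weak type} $t\in(0,1]^{k+1}$ if, for all $\lambda>0$ and all sets $E_i$ of finite measure,
\begin{equation}\label{rwt}
\lambda\,\big|\{|\mathcal T(\chi_{E_1},\dots,\chi_{E_{k+1}})|>\lambda\}\big|^{t_1+\dots+t_{k+1}}\le C\prod_i|E_i|^{t_i}.
\end{equation}
Taking geometric means shows that the set of such $t$ is convex.

\begin{thm}[\cite{GLLZ}]\label{thm:B}
If $\mathcal T$ is of restricted weak type at the vertices of a nondegenerate simplex, and $(1/p_1,\dots,1/p_{k+1})$ is interior to it, then $\mathcal T$ is bounded from $L^{p_1}\times\dots\times L^{p_{k+1}}$ into $L^p$, where $\frac1p=\sum_i\frac1{p_i}$. The bound depends only on the exponents and the constants in \eqref{rwt}.
\end{thm}

We also use the Calder\'on-Zygmund decomposition at height $1$. For $f\in L^1$ it gives disjoint cubes $Q$ and $f=g+\sum_Qb_Q$, with $b_Q$ supported in $Q$ and
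\begin{equation}\label{CZ}
\begin{gathered}
|g|\le2^n,\qquad \|g\|_{L^1}\le\|f\|_{L^1},\qquad V:=\sum_Q|Q|\le\|f\|_{L^1},\\
\int b_Q=0,\qquad \|b_Q\|_{L^1}\lesssim|Q| .
\end{gathered}
\end{equation}

\section{Poincar\'e-type inequalities along segments}\label{sec:poincare}

For $y\in\rn$, $\omega\in\sph$ and $r>0$ define
\[
X_rg(y,\omega):=\sup_{|\alpha|\le r}\frac1r\Big|\int_0^\alpha g(y+t\omega)\,dt\Big| .
\]
Polar coordinates give the potential estimate
\begin{equation}\label{potential}
\int_{\sph}X_rg(y,\omega)\,d\omega\le\frac2r\int_{B(y,r)}\frac{|g(z)|}{|z-y|^{n-1}}\,dz .
\end{equation}
If $n<q<\infty$, then $t^{-(n-1)/(q-1)}$ is integrable near $0$. H\"older's inequality in $t$, followed by polar coordinates, therefore gives
\begin{equation}\label{morrey}
\|X_rg(y,\cdot)\|_{L^q(\sph)}\lesssim\av{|g|^q}{B(y,r)}^{1/q}.
\end{equation}

To a cube $Q$ and an integer $s\ge1$ we always attach
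\begin{equation}\label{scales}
r:=2^sd(Q),\qquad \tau:=2^{s/2}d(Q),\qquad B_s(Q):=B(c_Q,6r).
\end{equation}
Our goal in this section is the following estimate.

\begin{theor}\label{thm:poincare}
Let $\varepsilon:=\frac1{16(n+2)}$ and $s\ge1$. Suppose $|g|\le1$, $|w|\le1$ and $w\in L^1$. There is a function $G\ge0$ with
\[
\|G\|_{L^2}\lesssim2^{-\varepsilon s}\|w\|_{L^1}^{1/2}
\]
such that, for every cube $Q$ with $\av{|w|}{B_s(Q)}>2^{-\varepsilon s}$,
\[
\sup_{y\in Q}\int_{\sph}X_{4r}(g-S_\tau g)(y,\omega)\,d\omega\lesssim2^{-\varepsilon s}+\av{G}{Q}.
\]
The implicit constants depend only on $n$.
\end{theor}

\begin{remark}
The left-hand side need not be small for a given cube, as the example in the Introduction shows. The content of the theorem is that one function $G$, small in $L^2$, accounts for the exceptional cubes at all scales.
\end{remark}

\subsection{Representation formula}
Let $0<\beta\le1$ and let $\{e_\nu\}$ be a maximal $\beta$-separated subset of $\sph$. It has $O(\beta^{1-n})$ elements. Partition $\sph$ into Borel sets $E_\nu\subset\{|\omega-e_\nu|\le\beta\}$. Take a smooth $\zeta:\re\to[0,1]$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Following \cite{S1}, let $P_\nu$ be the Fourier multiplier with symbol
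\[
\pi_\nu(\xi):=\zeta\Big(\frac{\xi\cdot e_\nu}{\beta|\xi|}\Big).
\]

\begin{lemma}[Representation formula]\label{lem:rep}
For $\omega\in E_\nu$ and $\tau>0$ there is $\Phi\in L^1$, with $\|\Phi\|_{L^1}\lesssim\beta^{-n-2}\tau$, such that for all $g\in\mathcal S(\rn)$,
\begin{equation}\label{rep}
g-S_\tau g=\omega\cdot\nabla(\Phi*g)+(I-S_\tau)P_\nu g\qquad\text{everywhere}.
\end{equation}
\end{lemma}

\begin{proof}
With the convention $\widehat g(\xi)=\int g(x)e^{-ix\cdot\xi}dx$, define
\[
\widehat\Phi(\xi):=\big(1-\widehat\varphi(\tau\xi)\big)\frac{1-\pi_\nu(\xi)}{i\,\xi\cdot\omega}.
\]
Both sides of \eqref{rep} then have the same integrable Fourier transform. On the support of $1-\pi_\nu$ we have $|\xi\cdot e_\nu|\ge2\beta|\xi|$, and so $|\xi\cdot\omega|\ge\beta|\xi|$. Since $\varphi$ is even, $1-\widehat\varphi$ vanishes to second order at the origin. Consequently,
\[
|\partial^\gamma\widehat\Phi(\xi)|\lesssim\beta^{-n-2}\min\{1,(\tau|\xi|)^2\}\,|\xi|^{-1-|\gamma|},\qquad|\gamma|\le n+1 .
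\]
Integrating by parts $n+1$ times, we see that the inverse Fourier transform of $\eta(2^{-l}\cdot)\widehat\Phi$ has $L^1$ norm at most $C\beta^{-n-2}2^{-l}\min\{1,(\tau2^l)^2\}$. Summing over $l\in\mathbb Z$ gives the claim.
\end{proof}

\subsection{Boundedness properties of the majorant}
Consider the tube
\[
R_\nu:=\{z:\ |z\cdot e_\nu|\le1,\ |z-(z\cdot e_\nu)e_\nu|\le\beta\}
\]
and the maximal function $M_\nu h(y):=\sup_{t>0}\av{|h|}{y+tR_\nu}$. By a linear change of variables, $M_\nu$ is bounded on $L^2$ uniformly in $\beta$ and $\nu$. Define the sublinear operator
\[
\G_\beta g:=\beta^{n-1}\sum_\nu M_\nu M(P_\nu g).
\]

\begin{prop}\label{prop:G}
We have $\|\G_\beta g\|_{L^2}\lesssim\beta^{1/2}\|g\|_{L^2}$. Moreover, for $g\in L^2\cap L^\infty$, any $R,\tau>0$, any cube $Q$ and any $y\in Q$,
\begin{equation}\label{pointwise}
\int_{\sph}X_R(g-S_\tau g)(y,\omega)\,d\omega\lesssim\Big(\frac{\tau}{\beta^{n+2}R}+\frac{d(Q)}{\beta R}\Big)\|g\|_{L^\infty}+\av{\G_\beta g}{Q}.
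\end{equation}
\end{prop}

\begin{proof}
For $\xi\neq0$, only $O(\beta^{2-n})$ of the points $e_\nu$ lie in the band $\{e:|\xi\cdot e|\le3\beta|\xi|\}$. Thus $\sum_\nu\pi_\nu^2\lesssim\beta^{2-n}$. By the Cauchy-Schwarz inequality and Plancherel's theorem,
\[
\|\G_\beta g\|_{L^2}\lesssim\beta^{n-1}\beta^{\frac{1-n}2}\Big(\sum_\nu\|P_\nu g\|_{L^2}^2\Big)^{1/2}\lesssim\beta^{1/2}\|g\|_{L^2}.
\]

We prove \eqref{pointwise} first for $g\in C_c^\infty$. Put $t_0:=d(Q)/\beta$ and $h_\nu:=M(P_\nu g)$, and let $\omega\in E_\nu$. In the integral defining $X_R$, we bound the part $|t|\le t_0$ by $2t_0\|g\|_{L^\infty}$. On the remaining interval we use \eqref{rep}. The first term there is a derivative along the segment, so its integral is at most $2\|\Phi\|_{L^1}\|g\|_{L^\infty}$. The second term is pointwise at most $Ch_\nu$. Therefore
\begin{equation}\label{line}
R\,X_R(g-S_\tau g)(y,\omega)\lesssim(t_0+\beta^{-n-2}\tau)\|g\|_{L^\infty}+\int_{t_0\le|t|\le R}h_\nu(y+t\omega)\,dt .
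\end{equation}
Let $y'\in Q$ and $t_1\ge t_0$. Then $y-y'\in t_1R_\nu$, so
\[
\{y+t\omega:\ t_1\le|t|\le2t_1,\ \omega\in E_\nu\}\subset y'+3t_1R_\nu .
\]
Polar coordinates give
\[
\int_{E_\nu}\int_{t_1\le|t|\le2t_1}h_\nu(y+t\omega)\,dt\,d\omega\lesssim t_1^{1-n}\int_{y'+3t_1R_\nu}h_\nu\lesssim t_1\beta^{n-1}M_\nu h_\nu(y').
\]
Sum over $t_1=2^it_0\le R$, $i\geq0$, and over $\nu$. The last term of \eqref{line}, integrated over the sphere, is then at most $CR\,\G_\beta g(y')$. Averaging over $y'\in Q$ proves \eqref{pointwise}.

For general $g$, take $g_i\in C_c^\infty$ with $\|g_i\|_{L^\infty}\le\|g\|_{L^\infty}$ and $g_i\to g$ a.e.\ and in $L^2$. For each fixed $y$, the left-hand side of \eqref{pointwise} converges by \eqref{potential} and dominated convergence. The last term converges because $\G_\beta$ is sublinear and bounded on $L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poincare}}
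Let $U:=\{Mw>2^{-\varepsilon s}\}$, so that $|U|\lesssim2^{\varepsilon s}\|w\|_{L^1}$. Set $\beta:=2^{-4\varepsilon s}$ and $G:=\G_\beta(g\chi_U)$. Then
\[
\|G\|_{L^2}\lesssim2^{-2\varepsilon s}|U|^{1/2}\lesssim2^{-\varepsilon s}\|w\|_{L^1}^{1/2}.
\]
If $\av{|w|}{B_s(Q)}>2^{-\varepsilon s}$, then $B_s(Q)\subset U$. For $y\in Q$, the quantity $X_{4r}(g-S_\tau g)(y,\omega)$ involves only values of $g$ in $B_s(Q)$, so we may replace $g$ by $g\chi_U$. Now apply \eqref{pointwise} with $R=4r$, noting that
\[
\frac{d(Q)}{\beta r}\le\frac{\tau}{\beta^{n+2}r}=2^{-s/4}\le2^{-\varepsilon s}.
\]
This completes the proof. \qed

\section{Weak type $(1,1)$ estimates for maximal truncations}\label{sec:weak}

Let $D$ be a closed convex subset of the closed unit polydisc of $\mathbb C^N$, and let $a=(a_1,\dots,a_N):\rn\to D$. Then $m_{x,y}a$ and $S_\tau a$ also take values in $D$. Suppose that $F:D\to\mathbb C$ satisfies
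\begin{equation}\label{Flip}
|F|\le1,\qquad |F(z)-F(z')|\le\sum_{i=1}^NL_i|z_i-z_i'| .
\end{equation}
Put $L:=\sum_iL_i$ and $\Lambda:=\log(2+L)$. Implicit constants in Theorem \ref{thm:weak}, Proposition \ref{prop:horm} and their proofs depend only on $n$ and $\delta$.

\begin{theor}\label{thm:weak}
Assume \eqref{K1}, \eqref{Flip} and $A:=\sup_{\rho>0}\|T_\rho\|_{L^2\to L^2}<\infty$. Then
\[
\|T^*f\|_{L^{1,\infty}}\lesssim(A+\Lambda)\|f\|_{L^1}.
\]
\end{theor}

\subsection{A substitute for H\"ormander's condition}
Write $\K(x,y):=K(x-y)F(m_{x,y}a)$.

\begin{prop}\label{prop:horm}
Let $|w|\le1$ and $w\in L^1$. There is $G\ge0$ with $\|G\|_{L^2}\lesssim\|w\|_{L^1}^{1/2}$ such that, for every cube $Q$ and all $y,y'\in Q$,
\[
\int_{\rn\setminus Q^*}|\K(x,y)-\K(x,y')|\,|w(x)|\,dx\lesssim\Lambda+\av{G}{Q}.
\]
The same statement holds for the transposed kernel.
\end{prop}

\begin{proof}
With the notation \eqref{scales}, set
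\[
\K_s(x,y):=K_r(x-y)F(m_{x,y}a),\qquad\widetilde\K_s(x,y):=K_r(x-y)F(m_{x,y}S_\tau a).
\]
If $x\notin Q^*$ and $y\in Q$, then $|x-y|\ge\frac52d(Q)$, so $\K(x,y)=\sum_{s\ge1}\K_s(x,y)$. It suffices to sum
\[
I_s:=\int|\K_s(x,y)-\K_s(x,y')|\,|w(x)|\,dx .
\]
By \eqref{Kr},
\begin{equation}\label{trivial}
I_s\lesssim\av{|w|}{B_s(Q)}\le1 .
\end{equation}
Since $\|\nabla S_\tau a_i\|_{L^\infty}\lesssim1/\tau$, the bounds \eqref{Kr} and \eqref{Flip} give
\[
\int|\widetilde\K_s(x,y)-\widetilde\K_s(x,y')|\,dx\lesssim2^{-\delta s}+L\,2^{-s/2}.
\]
If $x=y+t\omega$ with $r/2\le t\le2r$, then $|m_{x,y}h|\le8X_{4r}h(y,\omega)$ for every bounded $h$. Hence
\[
\int|\K_s(x,y)-\widetilde\K_s(x,y)|\,dx\lesssim\sum_iL_i\int_{\sph}X_{4r}(a_i-S_\tau a_i)(y,\omega)\,d\omega,
\]
and likewise at $y'$. Let $G_{s,i}$ be given by Theorem \ref{thm:poincare} for $g=a_i$. If $\av{|w|}{B_s(Q)}\le2^{-\varepsilon s}$ we use \eqref{trivial}, and otherwise we use the last two estimates. In both cases,
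\[
I_s\lesssim2^{-\delta s}+(1+L)2^{-\varepsilon s}+\sum_iL_i\av{G_{s,i}}{Q}.
\]
Let $s_0$ be the least integer with $2^{\varepsilon s_0}\ge2+L$, so that $s_0\lesssim\Lambda$. Use \eqref{trivial} for $s<s_0$ and the last estimate for $s\ge s_0$. The claim follows with $G:=\sum_{s\ge s_0}\sum_iL_iG_{s,i}$.

Since $m_{x,y}=m_{y,x}$, the transposed kernel has the same form, with $K(-u)$ in place of $K(u)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weak}}
By homogeneity it is enough to show that $|\{T^*f>C(A+\Lambda)\}|\lesssim\|f\|_{L^1}$ for some constant $C$. Write $f=g+b$, $b=\sum_Qb_Q$, as in \eqref{CZ}.

\subsubsection*{The bound for $g$}
We follow Cotlar's argument. Let $G$ be given by Proposition \ref{prop:horm} for the transposed kernel and $w=2^{-n}g$. Fix $\rho_0>0$. Given $x$ and $\rho\ge2\rho_0$, let $P$ be a cube centered at $x$ with diameter $\rho/3$, so that $P^*=B(x,\rho)$. For every $x'\in P$,
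\begin{align*}
|T_\rho g(x)-T_{\rho_0}(g\chi_{\rn\setminus P^*})(x')|&\le\int_{\rn\setminus P^*}|\K(x,y)-\K(x',y)|\,|g(y)|\,dy\\
&\lesssim\Lambda+\av{G}{P}.
\end{align*}
Also $\av{|T_{\rho_0}(g\chi_{P^*})|}{P}\lesssim A$, by the $L^2$ bound. Averaging in $x'$ yields
\[
\sup_{\rho\ge2\rho_0}|T_\rho g(x)|\lesssim A+\Lambda+M(T_{\rho_0}g)(x)+MG(x).
\]
The last two terms have $L^2$ norm at most $C(A+1)\|f\|_{L^1}^{1/2}$. Chebyshev's inequality and the monotone limit $\rho_0\to0$ give $|\{T^*g>C(A+\Lambda)\}|\lesssim\|f\|_{L^1}$ for large $C$.

\subsubsection*{The bound for $b$}
The set $\bigcup_Q Q^*$ has measure $O(V)$. Let $x$ lie outside it. A cube $Q$ that meets the sphere $\{y:|x-y|=\rho\}$ satisfies $d(Q)\le2\rho/5$, so it is contained in $\{\rho/2\le|x-y|\le2\rho\}$. The total contribution of these cubes to $T_\rho b(x)$ is at most $C\rho^{-n}\sum|Q|\lesssim1$. By the cancellation of the remaining $b_Q$,
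\[
T^*b(x)\le C+H(x),\qquad H(x):=\sum_Q\int|\K(x,y)-\K(x,c_Q)|\,|b_Q(y)|\,dy .
\]
Let $E\subset\{H>\Lambda\}\setminus\bigcup_Q Q^*$ have finite measure. Proposition \ref{prop:horm} with $w=\chi_E$ gives a function $G$ for which
\[
\Lambda|E|\le\int_EH\lesssim\sum_Q|Q|\big(\Lambda+\av{G}{Q}\big)\lesssim\Lambda V+V^{1/2}|E|^{1/2}.
\]
Since $\Lambda\ge\log2$, we conclude that $|E|\lesssim V\le\|f\|_{L^1}$. \qed

\subsection{Proof of Theorem \ref{thm:main1}}
For (a), normalize $\|a_i\|_{L^\infty}=1$ and take $F(z)=z_1\cdots z_k$ on the closed unit polydisc. Then $L=k$, and the result follows from \eqref{L2} and Theorem \ref{thm:weak}.

For (b), it remains to check that $A<\infty$. This is due to Christ and Journ\'e, and we recall the argument. We may assume that $|a|\le1$ and $F\in C_c^\infty(\re^N)$. For $\lambda\in\re^N$ put $\mu:=1+|\lambda|^2$ and $c:=(|\lambda|^2+i\lambda\cdot a)/\mu$. Then $|c|\le1$ and
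\[
e^{i\lambda\cdot m_{x,y}a}=e^{1-\mu}\sum_{k\ge0}\frac{\mu^k}{k!}(m_{x,y}c)^k .
\]
The term $k=0$ gives a classical singular integral. By \eqref{L2}, the truncated operators with $F(z)=e^{i\lambda\cdot z}$ have $L^2$ norm at most $Ce^{-\mu}\sum_k(1+k)^3\mu^k/k!\lesssim\mu^3$. Fourier inversion for $F$ finishes the proof. \qed

\begin{remark}
Suppose that $\lim_{\rho\to0}\int_{\rho<|u|<1}K$ exists. Then for $k=1$ the principal value \eqref{def:C} exists a.e.\ for all $a\in L^\infty$ and $f\in L^1$. Indeed, by Theorem \ref{thm:main1} it suffices to treat $f\in C_c^1$. This reduces matters to the convergence, for compactly supported $a$, of
\[
\int_{\rho<|u|<1}K(u)\,m_{x,x-u}a\,du=\int_0^1\int_{t\rho<|v|<t}t^{-n}K(v/t)\,a(x-v)\,dv\,dt .
\]
For each $t$ the inner integral converges a.e.\ by the classical theory. It is dominated by twice a maximal singular integral of $a$, whose $L^2$ norm is bounded uniformly in $t$. Fubini's theorem and dominated convergence now apply.
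\end{remark}

\section{Multilinear estimates with one input in $L^1$}\label{sec:multi}

In this section $K$ is a Calder\'on-Zygmund kernel with compact support in $\rn\setminus\{0\}$ and all inputs are bounded, so all integrals converge absolutely. Constants may depend on $k$ and the exponents, but not on the support of $K$.

\begin{theor}\label{thm:multi}
Let $k\ge1$ and $1\le j\le k+1$. Suppose that
\[
p_j=1,\qquad n<p_i\le\infty\ \text{ for } i\ne j,\qquad\sum_{i\ne j}\frac1{p_i}<1 .
\]
Then, with $\frac1p=\sum_{i=1}^{k+1}\frac1{p_i}$,
\[
\|\C(f_1,\dots,f_{k+1})\|_{L^{p,\infty}}\lesssim\prod_{i=1}^{k+1}\|f_i\|_{L^{p_i}}.
\]
\end{theor}

\subsection{A Leibniz-type rule for the oscillation}
We pair $\C$ with a function $f_0$ and isolate $f_j$. Put $t_0:=0$ and $t_{k+1}:=1$. For a kernel $\kappa$ define
\[
\B_\kappa(y):=\int_{\rn}\kappa(u)\int_{[0,1]^k}\prod_{\substack{0\le i\le k+1\\ i\ne j}}f_i\big(y+(t_j-t_i)u\big)\,dt_1\cdots dt_k\,du .
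\]
The substitution $y=x-t_ju$ shows that
\begin{equation}\label{dual}
\int f_0\,\C(f_1,\dots,f_{k+1})=\int f_j\,\B_K .
\end{equation}

\begin{lemma}\label{lem:B}
Let $\kappa$ be supported in $\{r/4\le|u|\le4r\}$, with $|\kappa|\le r^{-n}$.
\begin{enumerate}[(a)]
\item We have $|\B_\kappa(y)|\lesssim\int_{\sph}\prod_{i\ne j}X_{4r}|f_i|(y,\omega)\,d\omega$.
\item Suppose also that $|\partial_t\kappa(t\omega)|\le Hr^{-n-1}$ for some $H\ge1$. If $l\ne j$ and $|f_i|\le1$ for $i\ne j,l$, then
\[
|\B_\kappa(y)|\lesssim H\int_{\sph}X_{4r}f_l(y,\omega)\,d\omega .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\le k$. Write $u=|u|\omega$, $\alpha=t_j|u|$ and $\gamma=(1-t_j)|u|$. Then $\B_\kappa(y)=\int_{\sph}W(\omega)\,d\omega$, where
\begin{gather*}
W(\omega)=\int_0^\infty\!\!\int_0^\infty\Psi(\alpha,\gamma)\,f_0(y+\alpha\omega)\,f_{k+1}(y-\gamma\omega)\,d\alpha\,d\gamma,\\
\Psi(\alpha,\gamma):=\kappa((\alpha+\gamma)\omega)\,(\alpha+\gamma)^{n-2}\prod_{\substack{1\le i\le k\\ i\ne j}}\frac1{\alpha+\gamma}\int_{-\gamma}^{\alpha}f_i(y+t\omega)\,dt .
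\end{gather*}
On the support of $\Psi$ we have $r/4\le\alpha+\gamma\le4r$. The $i$th average is therefore at most $CX_{4r}f_i(y,\omega)$, and the remaining factor of $\Psi$ is $O(r^{-2})$. This proves (a), and also (b) when $1\le l\le k$.

Let $l=0$. For fixed $\gamma$, the function $\Psi(\cdot,\gamma)$ is Lipschitz with constant $O(Hr^{-3})$ and vanishes for $\alpha\ge4r$. Integrate by parts in $\alpha$ against the primitive $\int_0^\alpha f_0(y+t\omega)\,dt$. It vanishes at $\alpha=0$ and is at most $4rX_{4r}f_0(y,\omega)$ for $\alpha\le 4r$. Hence $|W(\omega)|\lesssim HX_{4r}f_0(y,\omega)$. The case $l=k+1$ is symmetric.

If $j=k+1$, then
\[
W(\omega)=\int_0^\infty\kappa(\alpha\omega)\,\alpha^{n-1}\prod_{i=1}^k\Big(\frac1\alpha\int_0^\alpha f_i(y+t\omega)\,dt\Big)f_0(y+\alpha\omega)\,d\alpha,
\]
and the same estimates and integration by parts apply.
\end{proof}

We write $\osc_Qh:=\sup_{y,y'\in Q}|h(y)-h(y')|$. Recall from \eqref{scales} that $r$ depends on $Q$ and $s$.

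\begin{prop}\label{prop:leibniz}
Let $\varepsilon_1:=\varepsilon\delta/(2n)$. Suppose $|f_i|\le1$ for all $i\ne j$, and $f_0\in L^1$. For every $s\ge1$ and every family of disjoint cubes of total measure $V$,
\[
\sum_Q|Q|\osc_Q\B_{K_r}\lesssim2^{-\varepsilon_1s}\big(V+V^{1/2}\|f_0\|_{L^1}^{1/2}\big).
\]
\end{prop}

\begin{proof}
If $\av{|f_0|}{B_s(Q)}\le2^{-\varepsilon s}$, then Lemma \ref{lem:B}(a) and \eqref{morrey} with $q=2n$ give $|\B_{K_r}|\lesssim2^{-\varepsilon s/(2n)}$ on $Q$. These cubes contribute $O(2^{-\varepsilon_1s}V)$.

For any other cube, put $\sigma:=\frac142^{-\varepsilon s/2}$ and $\kappa:=S_{\sigma r}K_r$. By \eqref{Kr},
\[
|\kappa|\lesssim r^{-n},\qquad|\nabla\kappa|\lesssim\sigma^{-1}r^{-n-1},\qquad|K_r-\kappa|\lesssim\sigma^\delta r^{-n}.
\]
In particular $|\B_{K_r}-\B_\kappa|\lesssim\sigma^\delta$. Let $\widetilde\B_\kappa$ be obtained from $\B_\kappa$ by replacing every $f_i$ with $S_\tau f_i$. It is Lipschitz with constant $O(1/\tau)$, so $\osc_Q\widetilde\B_\kappa\lesssim2^{-s/2}$. Replacing the functions one at a time and using Lemma \ref{lem:B}(b), we get
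\[
|\B_\kappa(y)-\widetilde\B_\kappa(y)|\lesssim\sigma^{-1}\sum_{l\ne j}\int_{\sph}X_{4r}(f_l-S_\tau f_l)(y,\omega)\,d\omega .
\]
Let $G$ be the sum of the functions given by Theorem \ref{thm:poincare} for $w=f_0$ and $g=f_l$, $l\ne j$. Then
\[
\osc_Q\B_{K_r}\lesssim\sigma^\delta+2^{-s/2}+\sigma^{-1}\big(2^{-\varepsilon s}+\av{G}{Q}\big).
\]
To finish, multiply by $|Q|$, sum, and use $\sum_Q\int_QG\lesssim2^{-\varepsilon s}V^{1/2}\|f_0\|_{L^1}^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:multi}}
Our class of kernels is invariant under $K\mapsto t^nK(t\,\cdot)$. Rescaling $f_i$ to $t^{n/p_i}f_i(t\,\cdot)$, we see that it suffices to prove
\[
|\{|\C(f_1,\dots,f_{k+1})|>1\}|\lesssim1\qquad\text{when } \|f_i\|_{L^{p_i}}=1 \text{ for all } i .
\]
Write $f_j=g+b$ as in \eqref{CZ}, so that $V\le1$. Choose $q<\infty$ with $\frac1q+\sum_{i\ne j}\frac1{p_i}<1$. Since $\|g\|_{L^q}\lesssim1$, Theorem \ref{thm:A} and Chebyshev's inequality handle the contribution of $g$.

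Let $\C_b$ be the output with $b$ in the $j$th position. Let $Z$ be the union of the balls $Q^*$ and the sets $\{M(|f_i|^{p_i})>1\}$, for $i\ne j$ with $p_i<\infty$. Then $|Z|\lesssim1$. Let $E\subset\{|\C_b|>1/2\}\setminus Z$ have finite measure, and put $f_0:=\chi_E\,\overline{\C_b}/|\C_b|$.

A segment that meets $Q$ and has an endpoint outside $Q^*$ has length at least $\frac52d(Q)$. So, in the term containing $b_Q$, we may replace $K$ by $\sum_{s\ge1}K_{2^sd(Q)}$. By \eqref{dual} and the cancellation of $b_Q$,
\begin{equation}\label{E}
|E|\lesssim\sum_{s\ge1}\sum_Q|Q|\osc_Q\B_{K_r}.
\end{equation}

Fix $s$ and put $\theta:=\varepsilon_1/(2k)$. For the $k$ indices $i\ne0,j$, split $f_i=f_i'+f_i''$, where $f_i':=f_i\chi_{\{|f_i|\le2^{\theta s}\}}$. Note that $f_i''=0$ if $p_i=\infty$. By Proposition \ref{prop:leibniz}, the term involving only the functions $f_i'$ contributes at most
\[
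C\,2^{k\theta s}2^{-\varepsilon_1s}(1+|E|^{1/2})=C\,2^{-\varepsilon_1s/2}(1+|E|^{1/2})
\]
to the inner sum in \eqref{E}.

Every other term contains some $f_l''$ with $p_l<\infty$. Such a term vanishes on $Q$ unless $B_s(Q)$ meets $E$. In that case $\av{|f_i|^{p_i}}{B_s(Q)}\le1$ for each $i\neq0,j$ with $p_i<\infty$. Choose exponents $n<q_i<p_i$ with $\sum_{i\ne0,j}1/q_i\le1$. Lemma \ref{lem:B}(a), H\"older's inequality on $\sph$ and \eqref{morrey} bound the term on $Q$ by a multiple of
\[
\av{|f_l''|^{q_l}}{B_s(Q)}^{1/q_l}\prod_{i\ne0,j,l}\av{|f_i|^{q_i}}{B_s(Q)}^{1/q_i}\le2^{-\theta s(p_l/q_l-1)}.
\]
All these bounds are summable in $s$. Thus \eqref{E} gives $|E|\lesssim1+|E|^{1/2}$, and so $|E|\lesssim1$. \qed

\section{The optimal range of exponents}\label{sec:range}

We now prove Theorem \ref{thm:main2}.

\subsection{Sufficiency}
If $k\le n$ and $p_i>n$ for $i\ne j$, then $\sum_{i\ne j}1/p_i<1$. The positive part of (a) therefore follows from Theorem \ref{thm:multi}.

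For (b), let $\mathcal R$ be the convex set of points $t$ at which \eqref{rwt} holds uniformly for the smooth truncations. Fix $j$ and $t_i\in(0,1/n)$ for $i\ne j$. Then $t\in\mathcal R$ for $t_j=1$ by Theorem \ref{thm:multi}, and for small $t_j>0$ by Theorem \ref{thm:A}. Hence $\mathcal R$ contains the boxes
\[
\mathcal V_j:=\{t:\ 0<t_j<1,\ 0<t_i<1/n\text{ for } i\ne j\}.
\]
Suppose that $t_i=1/p_i>0$ satisfy \eqref{range}. Then $\sum_i(t_i-1/n)_+<1-1/n$, so there is $0<b<1/n$ with $h:=\sum_i(t_i-b)_+<1-b$. If $h=0$, then $t\in\mathcal V_1$. Otherwise,
\[
t=\sum_{j:\,t_j>b}\frac{t_j-b}{h}\,t^{(j)},
\]
where $t^{(j)}\in\mathcal V_j$ has $j$th coordinate $b+h$ and other coordinates $\min\{t_i,b\}$. Thus $\mathcal R$ contains the open set defined by \eqref{range}, and Theorem \ref{thm:B} gives the strong bounds.

\subsection{Necessity}
This part is valid for every $k\geq1$. Choose $u_0$ with $K(u_0)\ne0$. By continuity there is $0<c<|u_0|/4$ such that
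\[
\operatorname{Re}\big(\overline{K(u_0)}K(x-y)\big)\ge|K(u_0)|^2/2,\qquad x\in B(u_0,c),\ y\in B(0,c).
\]
We use a smooth truncation that agrees with $K$ at these points $x-y$. For small $\lambda>0$, let each input be one of
\[
\chi_{B(0,c)},\qquad\chi_{B(0,\lambda)},\qquad\psi(z):=(\lambda+|z|)^{-1}\chi_{B(0,c)}(z).
\]
Assign to these functions the numbers $1$, $\lambda$ and $\log(1/\lambda)$, respectively, and let $\gamma_i$ be the number assigned to $f_i$.

Fix $x\in B(u_0,c)$ and consider the tube
\[
Y:=\{-tx+v:\ 0\le t\le c/(2|x|),\ |v|<\lambda/4\}\subset B(0,c).
\]
If $y=-tx+v\in Y$, the segment from $y$ to $x$ passes through $v/(1+t)\in B(0,\lambda/4)$ and continues for a length at least $c$. Hence $m_{x,y}f_i\gtrsim\gamma_i$ for $i\le k$. Also $\int_Yf_{k+1}\gtrsim\lambda^{n-1}\gamma_{k+1}$. All inputs are nonnegative, so
\begin{equation}\label{lower}
|\C(f_1,\dots,f_{k+1})|\gtrsim\lambda^{n-1}\prod_{i=1}^{k+1}\gamma_i\qquad\text{on } B(u_0,c).
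\end{equation}

Take $f_i=\chi_{B(0,\lambda)}$ for $i\in J$, and $f_i=\chi_{B(0,c)}$ otherwise. A bound into $L^{p,\infty}$ and \eqref{lower} imply $\lambda^{n-1+|J|}\lesssim\lambda^{n\sum_{i\in J}1/p_i}$. Letting $\lambda\to0$, we obtain
\[
\sum_{i\in J}\frac1{p_i}\le1+\frac{|J|-1}n .
\]
This proves the negative part of (b). If $p_j=1$, the choice $J=\{i,j\}$ gives $p_i\ge n$.

Finally, suppose that $p_j=1$ and $p_i=n$. Take $f_j=\chi_{B(0,\lambda)}$ and $f_i=\psi$, with all other inputs equal to $\chi_{B(0,c)}$. Since $\|\psi\|_{L^n}^n\lesssim\log(1/\lambda)$, a weak-type bound would give
\[
\lambda^n\log(1/\lambda)\lesssim\lambda^n\big(\log(1/\lambda)\big)^{1/n}.
\]
This fails as $\lambda\to0$, because $n\ge2$. The proof of Theorem \ref{thm:main2} is complete. \qed

\begin{thebibliography}{99}

\bibitem{BMMN} F. Bernicot, D. Maldonado, K. Moen and V. Naibo, \emph{Bilinear Sobolev-Poincar\'e inequalities and Leibniz-type rules}, J. Geom. Anal. \textbf{24} (2014), 1144--1180.

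\bibitem{Ca} C. P. Calder\'on, \emph{On commutators of singular integrals}, Studia Math. \textbf{53} (1975), 139--174.

\bibitem{Cen} X. Cen, \emph{Sharp logarithmic bounds and endpoint estimates for multilinear rough singular integral operators}, arXiv:2612.01785.

\bibitem{CJ} M. Christ and J.-L. Journ\'e, \emph{Polynomial growth estimates for multilinear singular integral operators}, Acta Math. \textbf{159} (1987), 51--80.

\bibitem{DL} Y. Ding and X. Lai, \emph{On a singular integral of Christ-Journ\'e type with homogeneous kernel}, Canad. Math. Bull. \textbf{61} (2018), 97--113.

\bibitem{GH} L. Grafakos and P. Honz\'ik, \emph{A weak-type estimate for commutators}, Int. Math. Res. Not. IMRN (2012), no. 20, 4785--4796.

\bibitem{GLLZ} L. Grafakos, L. Liu, S. Lu and F. Zhao, \emph{The multilinear Marcinkiewicz interpolation theorem revisited: the behavior of the constant}, J. Funct. Anal. \textbf{262} (2012), 2289--2313.

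\bibitem{H} P. Honz\'ik, \emph{Multilinear rough singular integral operators may not be of the weak type at the endpoint}, arXiv:2610.10856.

\bibitem{L} X. Lai, \emph{Multilinear estimates for Calder\'on commutators}, Int. Math. Res. Not. IMRN (2020), no. 20, 7097--7138.

\bibitem{LLS} F. Liu, S. Liu and M. Shi, \emph{A criterion on weak type $(1,1)$ bound of rough singular integrals}, arXiv:2608.22402.

\bibitem{S1} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. \textbf{9} (1996), 95--105.

\bibitem{S2} A. Seeger, \emph{A weak type bound for a singular integral}, Rev. Mat. Iberoam. \textbf{30} (2014), 961--978.

\bibitem{SSS} A. Seeger, C. K. Smart and B. Street, \emph{Multilinear singular integral forms of Christ-Journ\'e type}, Mem. Amer. Math. Soc. \textbf{257} (2019), no. 1231.

\end{thebibliography}
\end{document}
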